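\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{cor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}

\def\C{\mathbb C}
\def\F{\mathbb F}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\bk{\mathbf k}
\def\la{\lambda}
\def\si{\sigma}
\def\Ga{\Gamma}
\def\De{\Delta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{Quotients of Finitely Presented\\ Golod-Shafarevich Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finitely presented Golod-Shafarevich algebras are constructed, over every
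field of characteristic $0$, whose infinite-dimensional quotients all grow
exponentially. This gives a negative answer to the finitely presented case of
a question of Zelmanov. The proof combines slope filtrations of Kronecker
modules with two rank estimates which do not depend on the size of the module.

Two families of examples are obtained. The first has any given number
$d\ge2$ of generators and relations of a single degree. The second consists
of the very general quadratic algebras with $g$ generators and $r$ relations,
where $g$ is large and $g^{2-c}\le r<g^2/4$ for an absolute constant $c>0$.
The latter define frustration-free spin chains in which the bond dimension of
every ground state grows faster than any power of the length.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}

Let $B$ be a vector space of dimension $g$ over a field $\bk$, and let $T(B)$
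be its tensor algebra. Let
$$A=T(B)/(R)$$
be the quotient by homogeneous relations, $r_i$ of which have degree
$i\ge2$. The algebra $A$ is called {\em Golod-Shafarevich} if
\begin{equation}\label{GS_e}
1-gt+\sum_{i\ge2}r_it^i<0\qquad\text{for some}\quad t\in(0,1).
\end{equation}
By the theorem of Golod and Shafarevich \cite{GS}, such an algebra is
infinite-dimensional. For $r$ quadratic relations, \eqref{GS_e} holds
when $g\ge3$ and $r<g^2/4$. A survey of the subject is given in \cite{Er}.

The inequality \eqref{GS_e} survives the addition of a relation of
sufficiently high degree, so $A$ has many infinite-dimensional quotients.
Zelmanov \cite{Ze} asked whether one of them always has finite
Gelfand-Kirillov dimension, that is, polynomially bounded growth.
Smoktunowicz \cite{Sm1} found Golod-Shafarevich algebras, defined by
infinitely many relations, whose infinite-dimensional quotients all grow
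exponentially.

The results for finite presentations point the other way. Under
restrictions on the number and the degrees of the relations which are much
stronger than \eqref{GS_e}, Smoktunowicz and Bartholdi \cite{SB} produced
infinite-dimensional quotients of at most quadratic growth, and Smoktunowicz
\cite{Sm2} produced Noetherian quotients of linear growth. As far as we know,
Zelmanov's question has remained open for finitely presented algebras in
general, as has the variant in which the quotient is required to satisfy a
polynomial identity.

We show that both have a negative answer in characteristic $0$, already for
quadratic algebras. Over $\C$, the absence of small quotients is in fact
the generic behavior in most of the range $r<g^2/4$.

\subsection{Quadratic algebras}

All modules are left modules. A graded module is {\em cyclic} if it is
generated by one element of degree $0$. A property holds for a {\em very
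general} point of a complex variety if it holds outside a countable union of
proper closed subvarieties. Throughout, we set
$$c=\frac1{1300}\,.$$

\begin{main}\label{main_thm}
Let $\la\ge2$, let $g$ be sufficiently large in terms of $\la$, and let $r$
be an integer with
$$g^{2-c}\le r\le g^2 .$$
There is an $r$-dimensional subspace $R\subset\Q^g\otimes\Q^g$ such that, for
every field $\bk$ of characteristic $0$, the algebra $A=T(\bk^g)/(R)$ has the
following properties.
\begin{enumerate}[label=(\roman*)]
\item Every infinite-dimensional cyclic graded $A$-module $M$ satisfies
$\dim M_n\ge\la^n$ for all $n\ge0$.
\item Every graded $A$-module $M$ with $A_\ell M\ne0$ satisfies
$\dim M\ge2^{\sqrt\ell-1}$.
\end{enumerate}
For $\bk=\C$, both properties also hold for a very general $r$-dimensional
subspace $R\subset\C^g\otimes\C^g$.
\end{main}

Although (i) concerns graded modules, it controls all quotients of $A$,
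graded or not.

\subsection{Examples}

The first consequence is the answer to Zelmanov's question.

\begin{cor}\label{GS_cor}
Over every field of characteristic $0$, there is a finitely presented graded
Golod-Shafarevich algebra $A$ such that
\begin{enumerate}[label=(\roman*)]
\item every infinite-dimensional quotient algebra of $A$ has exponential
growth,
\item every quotient of $A$ satisfying a polynomial identity is
finite-dimensional,
\item the ideal $A_{>0}$ acts nilpotently on every finite-dimensional
$A$-module.
\end{enumerate}
The algebra $A$ can be taken to be quadratic. It can instead be taken to have
any prescribed number $d\ge2$ of generators, with all relations of one degree.
\end{cor}

The second consequence concerns spin chains. An orthogonal projection $\Pi$
of rank $r$ on $\C^g\otimes\C^g$ defines the Hamiltonians
\begin{equation}\label{chain_e}
\mathcal H_\ell=\sum_{i=1}^{\ell-1}\Pi_{i,i+1}
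\qquad\text{on}\quad(\C^g)^{\otimes\ell}.
\end{equation}
The chain is {\em frustration-free} if $\ker\mathcal H_\ell\ne0$ for all
$\ell$. Generic chains were studied by Movassagh, Farhi, Goldstone, Nagaj,
Osborne, and Shor \cite{MF}. They found product ground states for $r<g$, and
gave evidence that the ground states are highly entangled for
$g\le r\le g^2/4$.

\begin{cor}\label{chain_cor}
Let $g$ be large, let $g^{2-c}\le r<g^2/4$, and let $\Pi$ be a projection of
rank $r$ with very general kernel. The chain \eqref{chain_e} is
frustration-free, and every nonzero vector of $\ker\mathcal H_\ell$ has
Schmidt rank at least
$$\frac{2^{\sqrt\ell-1}}{\ell+1}$$
across some bond.
\end{cor}

In particular, such a chain has no family of matrix product ground states of
polynomial bond dimension, even if the matrices may vary from site to site.
The bound is on exact ranks; we make no claim about approximate ground states.

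\subsection{Methods}

Consider three consecutive graded pieces of a module. We call them a
{\em valley} if, in a stable sense, the middle piece is not much larger than
either neighbor. In Section \ref{Kr_sec}, we show that a module of slow growth
has a valley among its subquotients. In Section \ref{rel_sec}, we construct a
small space of quadratic relations which admits no valley of any dimension.

Several tools are taken from elsewhere. Balanced metrics on stable quiver
representations are due to King \cite{Ki}. Their use in detecting subspaces
shrunk by a tuple of matrices is the basis of operator scaling
\cite{Gu,GGOW}. Our first family of relations comes from the small-bias sets
of Pauli operators of Ambainis and Smith \cite{AS}. The second uses the
quadratic phase vectors of Wootters and Fields \cite{WF}; see \cite{KR} for
their fourth moments. The chain of spaces attached to a tensor in Sections
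\ref{lower_subs} and \ref{chain_subs} is Nisan's construction \cite{Ni}.
Derandomization with bounds independent of the width of a branching program
appears, in a classical setting, in the work of Hoza, Pyne, and Vadhan
\cite{HPV}.

\subsection{Other fields}

Hermitian metrics are essential to the proof, and we obtain no result in
positive characteristic. We have not tried to optimize $c$. The smallest
number of quadratic relations for which Theorem \ref{main_thm} holds is not
determined here.

\section{Kronecker modules}
\label{Kr_sec}

\subsection{Slopes}
\label{slope_subs}

We work over $\C$ unless stated otherwise. Let $B$ be a finite-dimensional
vector space. A {\em Kronecker module} over $B$ is a linear map
$$x\colon B\longrightarrow\Hom(P,Q),$$
where the {\em source} $P$ and the {\em target} $Q$ are finite-dimensional.
We write $x=(P,Q)$. A submodule is a pair of subspaces $(P',Q')$ with
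$x(B)P'\subset Q'$. The {\em slope} of a nonzero module is
$$\mu(x)=\frac{\dim P}{\dim Q}\in[0,\infty].$$
A nonzero module is {\em stable} if all its proper nonzero submodules have
smaller slope.

Every Kronecker module has an increasing filtration whose factors are stable
and have nonincreasing slopes. It is obtained by refining the
Harder-Narasimhan filtration. We call it a {\em slope filtration}. A submodule
or quotient inherits a filtration whose factors are submodules or quotients
of the stable factors. Hence the slope of a nonzero submodule is at most
that of the first factor, and the slope of a nonzero quotient is at least
that of the last.

Fix $\la\ge2$. We say that $x$ is
\begin{itemize}
\item {\em $\la$-injective} if all its nonzero submodules have slope at most
$\la$,
\item {\em $\la$-surjective} if all its nonzero quotients have slope at least
$1/\la$.
\end{itemize}
Each condition is equivalent to the same bound on all factors of a slope
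filtration. The class of $\la$-injective modules is closed under submodules
and extensions, and the class of $\la$-surjective modules is closed under
quotients. The module $x$ is $\la$-surjective if and only if its transpose
$x^t=(Q^*,P^*)$ is $\la$-injective. If $x$ is $\la$-injective, no nonzero
vector of $P$ is killed by all of $x(B)$.

\subsection{Balanced metrics}

Fix a basis of $B$, and denote the corresponding operators of $x$ by $x_a$.
We use the following case of \cite[Section 6]{Ki}.

\begin{thm}[King]\label{King_thm}
If $x=(P,Q)$ is stable and $P,Q\ne0$, there are Hermitian metrics on $P$ and
$Q$ and positive numbers $\alpha,\beta$ such that
\begin{equation}\label{bal_e}
\sum_a x_a^*x_a=\alpha\cdot1_P,\qquad\sum_a x_ax_a^*=\beta\cdot1_Q .
\end{equation}
\end{thm}

Taking traces gives $\beta/\alpha=\mu(x)$. Rescaling one of the metrics
multiplies $\alpha$ and $\beta$ by a common factor. In particular, if $x$ is
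stable, $P\ne0$, and $\mu(x)\le\la$, we can arrange that
\begin{equation}\label{bal_e2}
\sum_a x_a^*x_a=1_P,\qquad\sum_a x_ax_a^*\le\la\cdot1_Q .
\end{equation}

\subsection{Valleys}

Let $R\subset B\otimes B$ be a subspace. A {\em valley} for $R$ is a pair of
Kronecker modules $x=(P,Q)$ and $y=(Q,T)$ over $B$ such that
\begin{enumerate}[label=(V\arabic*)]
\item $Q\ne0$,
\item $x$ is $\la$-surjective and $y$ is $\la$-injective,
\item the map $B\otimes B\to\Hom(P,T)$ given by
$b\otimes b'\mapsto y(b)x(b')$ vanishes on $R$.
\end{enumerate}

\begin{thm}\label{valley_thm}
Let $s$ be sufficiently large in terms of $\la$, and let $B=\C^G$ with
$G=3^{1210s}$. There is a subspace $R\subset B\otimes B$, defined over
$\Q(e^{2\pi i/3})$, which has no valley and satisfies
$$\dim R\le\frac{252}{3^s-1}\,G^2 .$$
\end{thm}

Theorem \ref{valley_thm} is proved in Section \ref{rel_sec}. In the
remainder of this section, we deduce Theorem \ref{main_thm} from it.

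\subsection{Growth of graded modules}

Suppose that $R$ has no valley, and let $A=T(B)/(R)$.

\begin{lmm}\label{contr_lmm}
Every graded $A$-module $M$ with finite-dimensional graded pieces has a graded
submodule $C$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $C_n=M_n$, then $\dim(BM_n)\le\la^{-1}\dim M_n$.
\item If $C_n=0$ and $C_{n+1}=0$, then $\dim M_{n+1}\ge\la\dim M_n$.
\end{enumerate}
\end{lmm}

\begin{proof}
For each $n$, choose a slope filtration of the Kronecker module
$(M_n,M_{n+1})$. Let
$$(C_n,C'_{n+1})\subset(N'_n,N_{n+1})$$
be the steps made up of the factors of slope $>\la$ and of slope $\ge1/\la$,
respectively. Put $Q=(N_n+C_n)/C_n$. The module
$$x=(N'_{n-1},Q)$$
is a quotient of $(N'_{n-1},N_n)$, so it is $\la$-surjective. The module
$$y=(Q,\,M_{n+1}/C'_{n+1})$$
is a submodule of $(M_n/C_n,\,M_{n+1}/C'_{n+1})$, so it is $\la$-injective.
The composition $y(b)x(b')$ is induced by the action of $bb'$ on $M$, so (V3)
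holds. Since $R$ has no valley, $Q=0$. Thus,
\begin{equation}\label{NC_e}
N_n\subset C_n\qquad\text{for all }n.
\end{equation}
It follows that $BC_n\subset C'_{n+1}\subset N_{n+1}\subset C_{n+1}$, so
$C=\bigoplus C_n$ is a submodule.

Part (a) holds because $BC_n\subset C'_{n+1}$ and
$\la\dim C'_{n+1}\le\dim C_n$. In part (b), the vanishing of $C_n$ means that
$(M_n,M_{n+1})$ has no factor of slope $>\la$, so it is $\la$-injective.
By \eqref{NC_e}, $N_{n+1}=0$. Hence $B$ kills $N'_n$, and so $N'_n=0$. All
factors of $(M_n,M_{n+1})$ therefore have slope less than $1/\la$.
\end{proof}

\begin{prp}\label{growth_prp}
The algebra $A$ has properties (i) and (ii) of Theorem \ref{main_thm}.
\end{prp}

\begin{proof}
(i) Let $M$ be cyclic and infinite-dimensional. A graded submodule has finite
codimension exactly when it contains one of the finite-dimensional spaces
$M_n$, $n\ge0$. By Zorn's lemma, there is a maximal graded submodule of
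infinite codimension. After dividing by it, we may assume that every nonzero
graded submodule of $M$ has finite codimension.

Let $C$ be as in Lemma \ref{contr_lmm}. If $C\ne0$, then $C_n=M_n$ for all
large $n$. Since $M_{n+1}=BM_n$, part (a) would force $M$ to be
finite-dimensional. Hence $C=0$, and part (b) gives $\dim M_n\ge\la^n$.

(ii) We may assume that $m=\dim M$ is finite. We prove by induction on $m$ that
\begin{equation}\label{length_e}
A_\ell M\ne0\quad\Longrightarrow\quad\ell\le(1+\log_2m)^2 .
\end{equation}
After passing to a submodule and shifting the grading, $M$ is cyclic and
$M_\ell\ne0$. Choose a nonzero linear form on $M_\ell$, and divide $M$ by the
largest graded submodule whose degree $\ell$ part lies in its kernel. Then
$\dim M_\ell=1$, $M_{\ell+1}=0$, and every nonzero homogeneous element
generates a submodule containing $M_\ell$.

Let $C$ be as in Lemma \ref{contr_lmm}. Part (b) with $n=\ell$ shows that
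$C_\ell=M_\ell$. Let $a$ be the least degree with $C_a\ne0$. Let $b$ be the
greatest degree with $C_b\ne M_b$, or $-1$ if $C=M$. Parts (b) and (a) give
$$m\ge2^{a-1}\qquad\text{and}\qquad m\ge2^{\ell-b-1},$$
respectively. Thus, both $\ell-a$ and $b$ are at least $\ell-1-\log_2m$. If
this number is not positive, \eqref{length_e} is clear. Otherwise,
$$A_{\ell-a}\,C\ne0\qquad\text{and}\qquad A_b\,(M/C)\ne0 .$$
One of the modules $C$ and $M/C$ has dimension at most $m/2$. By induction,
$\ell-1-\log_2m\le(\log_2m)^2$, which implies \eqref{length_e}.
\end{proof}

\subsection{Proof of Theorem \ref{main_thm}}

Given $g$, let $s$ be the least integer with $G=3^{1210s}\ge g$. Then
$G\le3^{1210}g$ and $3^s\ge g^{1/1210}$. Add to the subspace of Theorem
\ref{valley_thm} its complex conjugate, and take the image of the sum under a
coordinate projection $\C^G\to\C^g$ in both factors. The result is a subspace
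of $\C^g\otimes\C^g$ which is defined over $\Q$ and has dimension
$$O\big(g^{2-1/1210}\big).$$
For large $g$, it is contained in a subspace $R_0$ of dimension $r$ defined
over $\Q$. The algebra $T(\C^g)/(R_0)$ is a graded quotient of an algebra to
which Proposition \ref{growth_prp} applies, so it satisfies (i) and (ii).

Both properties are statements about the Hilbert functions of cyclic graded
modules. Over any field of characteristic $0$, such a module is defined over
a countable subfield, and this subfield embeds in $\C$. The first assertion of
the theorem follows.

For the second, let $B=\C^g$ and fix integers $m_0=1,m_1,\ldots,m_n$. Consider
the tuples $(R,L_0,\ldots,L_n)$, where $R\in\Gr(r,B\otimes B)$ and
$L_i\subset B^{\otimes i}$ has codimension $m_i$, such that
$$B\otimes L_{i-1}\subset L_i\quad(i\ge1),\qquad
R\otimes B^{\otimes(i-2)}\subset L_i\quad(i\ge2).$$
They form a projective variety, so their image in $\Gr(r,B\otimes B)$ is
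closed. There are countably many such images. Let $R$ lie outside all those
which are proper subsets.

Suppose $T(B)/(R)$ has a cyclic graded module with Hilbert function
$(m_i)_{i\ge0}$. For each $n$, the corresponding image is then the whole
Grassmannian, so the fiber over $R_0$ is nonempty and compact. The inverse
limit of these fibers is nonempty. A point of the limit defines a cyclic graded
module $\bigoplus B^{\otimes i}/L_i$ over $T(B)/(R_0)$ with the same Hilbert
function. Hence (i) and (ii) hold for $R$. \qed

\section{Relations without valleys}
\label{rel_sec}

\subsection{Overview}
\label{over_subs}

We prove Theorem \ref{valley_thm} here. Define
\begin{equation}\label{const_e}
h=3^s-1,\qquad q=3^{242s},\qquad K=128\la h^2,\qquad
k=\big\lfloor100\,(2\la K^2)^{12}\big\rfloor+1 .
\end{equation}
For fixed $\la$, we have $k=O(h^{48})$. We take $s$ so large that
\begin{equation}\label{const_e2}
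hk^5\le q .
\end{equation}
Let $V=\C^q$, with basis indexed by $\F_q$, and let
$$B=V^{\otimes5},\qquad G=\dim B=q^5 .$$
All tensor powers of $V$ carry the product bases, which we declare to be
orthonormal.

For $S\subset[5]=\{1,\ldots,5\}$, let $V^S$ be the product of the factors
indexed by $S$, so that $B=V^S\otimes V^{S^c}$. A Kronecker module $y=(Q,T)$
over $B$ has $32$ {\em flattenings}
\begin{equation}\label{flat_e}
Q\otimes V^S\longrightarrow\Hom(V^{S^c},T),\qquad
v\otimes f\longmapsto\big(u\mapsto y(f\otimes u)v\big).
\end{equation}
Denote their ranks by $\rk_S(y)$. With respect to a filtration of $y$, the maps
\eqref{flat_e} are block triangular. Hence $\rk_S(y)$ is at least the sum of
the numbers $\rk_S$ of the factors.

The space $R$ is spanned by relations of two types. For a valley $(x,y)$,
those of the first type bound every flattening of $x^t$ from above
(Section \ref{upper_subs}). Those of the second type force some flattening of
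$x^t$ to exceed this bound (Sections \ref{restr_subs} and \ref{lower_subs}).
The estimates are compared in Section \ref{end_subs}.

\subsection{Entropy}

We write $\|\cdot\|$, $\|\cdot\|_1$, and $\|\cdot\|_2$ for the operator, trace,
and Hilbert-Schmidt norms. A {\em state} is a positive semidefinite operator
$\si$ of trace $1$. Its entropy is $\Ent(\si)=-\Tr(\si\log\si)$. For a
subspace $W$ with orthogonal projection $\pi_W$, put $\si(W)=\Tr(\si\pi_W)$.
The {\em marginals} of a unit vector in a tensor product are the partial
traces of the projection onto it. We use the following standard facts; see
\cite[Chapter 11]{NC}.
\begin{enumerate}[label=(E\arabic*)]
\item The marginals of a unit vector on complementary sets of factors have the
same nonzero eigenvalues. Their supports are the images of the two linear maps
defined by the vector.
\item $-\log\|\si\|\le\Ent(\si)\le\log\rk\si$.
\item If $\si$ acts on a space of dimension at most $n$ and $W\ne0$, then
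$$\Ent(\si)\le\log2+\si(W)\log\dim W+\big(1-\si(W)\big)\log n .$$
\item The entropy of the marginal is a submodular function of the set of
factors. This is the strong subadditivity theorem of Lieb and Ruskai \cite{LR}.
\end{enumerate}

Let $y=(Q,T)$ be a Kronecker module over $B$, with $D=\dim Q>0$ and with
metrics satisfying
\begin{equation}\label{bal_e3}
\sum_w y_w^*y_w=1_Q,\qquad\sum_w y_wy_w^*\le\la\cdot1_T .
\end{equation}
Then $y/\sqrt D$ is a unit vector in $Q^*\otimes(V^*)^{\otimes5}\otimes T$.
Let $H(S)+\log D$ be the entropy of its marginal on $Q^*\otimes(V^S)^*$. The
marginal on $Q^*$ is scalar, and the marginal on $T$ has norm at most $\la/D$.
By (E1), (E2), and (E4),
\begin{gather}
\label{H_e1}
H(\emptyset)=0,\qquad H([5])\ge-\log\la,\qquad
H(S)\le\log\frac{\rk_S(y)}{D},\\
\label{H_e2}
H(S)+H(S')\ge H(S\cap S')+H(S\cup S').
\end{gather}

For $1\le j\le5$, let $E_j=V^{\otimes j}$. If $|S|=j$, we identify $V^S$ with
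$E_j$ using the order of the factors. Any Kronecker module $y=(Q,T)$ over $B$
then defines, through \eqref{flat_e}, a Kronecker module
$$y^{(j)}=\Big(Q,\ \bigoplus_{|S|=j}\Hom(V^{S^c},T)\Big)$$
over $E_j$. The functor $y\mapsto y^{(j)}$ is exact.

\begin{lmm}\label{Han_lmm}
If $y$ is $\la$-injective, so is $y^{(j)}$.
\end{lmm}

\begin{proof}
By exactness and closure under extensions, we may assume that $y$ is stable
with $Q\ne0$. Choose metrics satisfying \eqref{bal_e3}. Let $(Q',T')$ be a
submodule of $y^{(j)}$ with $Q'\ne0$. The restriction $y'=(Q',T)$ of $y$ also
satisfies \eqref{bal_e3}. Let $H$ be its entropy function.

We use the averaging argument of Han's inequality \cite{Ha}. Let $H_i$ be the
mean of $H(S)$ over the sets of size $i$. Averaging \eqref{H_e2} over the pairs
of such sets with $|S\cap S'|=i-1$ gives $2H_i\ge H_{i-1}+H_{i+1}$. Hence
$$H_j\ge\frac j5\,H_5\ge-\log\la .$$
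By \eqref{H_e1}, $\rk_S(y')\ge\la^{-1}\dim Q'$ for some $S$ of size $j$. The
projection of $T'$ to the summand indexed by $S$ contains the image of this
flattening. Therefore $\dim T'\ge\la^{-1}\dim Q'$.
\end{proof}

\subsection{Relations of the first type}
\label{upper_subs}

Fix $j$, and write $E=E_j$ and $e=\dim E=3^\nu$, where $\nu=242sj$. Index the
basis $\{f_a\}$ of $E$ by $\F_3^\nu$, and let $\omega=\exp(2\pi i/3)$. The Weyl
operators
$$U_\gamma f_a=\omega^{\gamma''\cdot a}f_{a+\gamma'},\qquad
\gamma=(\gamma',\gamma'')\in\F_3^{2\nu},$$
are unitary and form an orthogonal basis of $\End(E)$. They satisfy
$$U_\gamma U_\delta U_\gamma^*=\chi_\delta(\gamma)\,U_\delta ,$$
where $\chi_\delta$ is a character of $\F_3^{2\nu}$, nontrivial if $\delta\ne0$.

Identify $\F_3^{2\nu}$ with the additive group of $\F_{e^2}$. Since $s$ divides
$2\nu$, the number $h$ divides $e^2-1$. Let $\Ga\subset\F_{e^2}^\times$ be the
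subgroup of index $h$. The sum of a nontrivial additive character over $\Ga$
is the mean of $h$ Gauss sums, each of modulus at most $e$. Thus,
\begin{equation}\label{Gauss_e}
|\Ga|=\frac{e^2-1}{h},\qquad
\Big|\sum_{\gamma\in\Ga}\chi_\delta(\gamma)\Big|\le e\quad\text{if }\delta\ne0 .
\end{equation}
Let $R_j\subset E\otimes E$ be the span of the tensors
$\sum_{a,b}(U_\gamma)_{ab}\,f_a\otimes f_b$ with $\gamma\in\Ga$. Then
$\dim R_j\le e^2/h$. For a Kronecker module $z=(Q,T)$ over $E$, define
$$\Sol(z)=\Big\{v\in\Hom(E,Q)\ :\
\sum_{a,b}(U_\gamma)_{ab}\,z(f_a)\,v(f_b)=0\ \text{ for all }\gamma\in\Ga\Big\}.$$

\begin{prp}\label{upper_prp}
If $z=(Q,T)$ is $\la$-injective, then $\dim\Sol(z)\le4\la h^2\dim Q$.
\end{prp}

\begin{proof}
The functor $\Sol$ is left exact. We may therefore assume that $z$ is stable,
with $D=\dim Q>0$ and with metrics as in \eqref{bal_e2}. Let
$$Z\colon Q\otimes E\longrightarrow T,\qquad Z(v\otimes f_a)=z(f_a)v,$$
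and put $Y=Z^*Z$. By \eqref{bal_e2}, $\Tr_EY=1_Q$ and $\|Y\|\le\la$. Hence
$\|Y\|_2^2\le\la D$.

Identify $\Hom(E,Q)$ with $Q\otimes E$ by $v\mapsto\sum_bv(f_b)\otimes f_b$,
and let $X$ be the orthogonal projection onto $\Sol(z)$. By definition,
$Z(1\otimes U_\gamma)X=0$ for $\gamma\in\Ga$. Therefore,
\begin{equation}\label{zero_e}
\Tr\big(Y\,\Phi(X)\big)=0,\qquad\text{where}\quad
\Phi(X)=\sum_{\gamma\in\Ga}(1\otimes U_\gamma)\,X\,(1\otimes U_\gamma)^* .
\end{equation}
Expand $X=\sum_\delta X_\delta\otimes U_\delta$. The terms are orthogonal, and
$X_0=e^{-1}\Tr_EX$. By \eqref{Gauss_e},
$$\Phi(X)=|\Ga|\,X_0\otimes1+X',\qquad\|X'\|_2\le e\,\|X\|_2=e\sqrt{\Tr X}\,.$$
Since $\Tr_EY=1_Q$, equation \eqref{zero_e} and the Cauchy-Schwarz inequality
give
$$\frac{|\Ga|}{e}\,\Tr X=\big|\Tr(YX')\big|\le e\sqrt{\la D\,\Tr X}\,.$$
As $e^2/|\Ga|\le2h$, we obtain $\Tr X\le4\la h^2D$.
\end{proof}

\subsection{Relations of the second type I}
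\label{restr_subs}

Let $\chi$ be a nontrivial additive character of $\F_q$. For $u,w\in\F_q$, let
$$\xi(u,w)=\big(\chi(ua^2+wa)\big)_{a\in\F_q}\in V .$$
Since $q$ is odd, an unordered pair of elements of $\F_q$ is determined by its
sum and its sum of squares. For uniformly random $(u,w)$, it follows that
\begin{equation}\label{mom_e}
\E\big(\xi_a\bar\xi_b\big)=\delta_{ab},\qquad
\E\big(\xi_a\bar\xi_b\xi_{a'}\bar\xi_{b'}\big)=
\begin{cases}1,&\text{if }(b,b')=(a,a')\text{ or }(a',a);\\
0,&\text{otherwise}.\end{cases}
\end{equation}
Fix distinct elements $l_1,\ldots,l_k\in\F_q$. For
$\theta=(u,w,u',w')\in\F_q^4$, put
$$\xi^{(i)}=\xi(u+l_iu',\,w+l_iw'),\qquad
F_\theta=\operatorname{span}\big(\xi^{(1)},\ldots,\xi^{(k)}\big)\subset V .$$
If $\theta$ is uniformly random, the vectors $\xi^{(i)}$ are pairwise
independent, and each satisfies \eqref{mom_e}. Define
\begin{equation}\label{F_e}
F=\sum_{\theta\in\F_q^4}F_\theta^{\otimes5}\subset B .
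\end{equation}
By \eqref{const_e2}, $\dim F\le q^4k^5\le G/h$.

The {\em deficiency} of a Kronecker module $z$ is
$$\df(z)=\max\big\{\dim U-\dim W\ :\ (U,W)\text{ is a submodule of }z\big\}.$$
The next lemma shows that $V$ can be replaced by one of the subspaces
$F_\theta$ with little change in deficiency. One additional operator, attached
to a symbol $\iota$, is kept throughout.

\begin{lmm}\label{restr_lmm}
Let $z=(P,Q)$ be a Kronecker module over $V\oplus\C\iota$, and let $z_\theta$
be its restriction to $F_\theta\oplus\C\iota$. Then
$$\E\,\df(z_\theta)\le\df(z)+\frac{\dim P+\dim Q}{\sqrt k}\,.$$
\end{lmm}

\begin{proof}
Let $(P_i,Q_i)$ be the factors of a slope filtration of $z$. The step made up
of the factors of slope $>1$ shows that
$$\df(z)\ge\sum_i\max(\dim P_i-\dim Q_i,\,0).$$
A submodule of $z_\theta$ induces submodules of the restricted factors, so
$\df(z_\theta)$ is at most the sum of their deficiencies. It is thus enough to
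prove, for stable $z$, that
\begin{equation}\label{restr_e}
\E\,\df(z_\theta)\le\max(\dim P-\dim Q,\,0)+\frac{\dim P+\dim Q}{\sqrt k}\,.
\end{equation}
This is clear if $P$ or $Q$ is zero. Otherwise, choose metrics satisfying
\eqref{bal_e} for the operators $z_a$, $a\in\F_q$, and $z_\iota$, scaled so that
$\max(\alpha,\beta)=1$. Put
$$L=\sum_{a\in\F_q}z_az_a^*\le1_Q,\qquad L'=\sum_{a\in\F_q}z_a^*z_a\le1_P .$$
By \eqref{mom_e}, each operator $Z_i=z(\xi^{(i)})$ satisfies $\E(Z_iZ_i^*)=L$
and
$$\E\,\Tr\big((Z_iZ_i^*)^2\big)
=\Tr(L^2)+\sum_{a\ne a'}\Tr\big(z_a^*z_a\,z_{a'}^*z_{a'}\big)
\le\Tr(L^2)+\Tr(L'^2).$$
Hence $\E\,\|Z_iZ_i^*-L\|_2^2\le\dim P$. Define
$$\De=\frac1k\sum_{i=1}^kZ_iZ_i^*-L,\qquad
\De'=\frac1k\sum_{i=1}^kZ_i^*Z_i-L' .$$
By pairwise independence, $\E\|\De\|_2^2\le(\dim P)/k$. In the same way,
$\E\|\De'\|_2^2\le(\dim Q)/k$. The Cauchy-Schwarz inequality then gives
\begin{equation}\label{err_e}
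\E\big(\|\De\|_1+\|\De'\|_1\big)\le2\sqrt{\frac{\dim P\,\dim Q}{k}}
\le\frac{\dim P+\dim Q}{\sqrt k}\,.
\end{equation}

Let $Z$ range over the $k+1$ operators $Z_i/\sqrt k$ and $z_\iota$. Then
$$\sum_ZZ^*Z=\alpha+\De',\qquad\sum_ZZZ^*=\beta+\De .$$
If $(U,W)$ is a submodule of $z_\theta$, then $Z\pi_U=\pi_WZ\pi_U$ for each
$Z$. Therefore,
$$\alpha\dim U-\|\De'\|_1\le\sum_Z\|Z\pi_U\|_2^2
\le\sum_Z\|\pi_WZ\|_2^2\le\beta\dim W+\|\De\|_1 .$$
Since $\alpha,\beta\le1$, we find
$$\dim U-\dim W\le(1-\alpha)\dim P+\|\De\|_1+\|\De'\|_1 .$$
Our scaling gives $\alpha=\min(1,\dim Q/\dim P)$. Together with \eqref{err_e},
this proves \eqref{restr_e}.
\end{proof}

\subsection{Relations of the second type II}
\label{lower_subs}

\begin{prp}\label{lower_prp}
Let $y=(Q,T)$ be a $\la$-injective Kronecker module over $B$ with $Q\ne0$. If
$y$ vanishes on the subspace $F$ of \eqref{F_e}, then
$$\sum_{S\subset[5]}\rk_S(y)>K\dim Q .$$
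\end{prp}

\begin{proof}
The factors of a slope filtration of $y$ also vanish on $F$, and the ranks
$\rk_S$ are superadditive. We may therefore assume that $y$ is stable, with
metrics satisfying \eqref{bal_e3}. Let $D=\dim Q$, and suppose that
\begin{equation}\label{small_e}
\rk_S(y)\le KD\qquad\text{for all }S\subset[5].
\end{equation}
We derive a contradiction. By \eqref{H_e1} and \eqref{H_e2},
\begin{equation}\label{Hlow_e}
H(S)\ge H([5])-H(S^c)\ge-\log(\la K)\qquad\text{for all }S\subset[5].
\end{equation}

\noindent{\it Step 1 (a chain of states):}
For $0\le j\le5$, let $\si_j$ be the marginal of $y/\sqrt D$ on the product of
the last $5-j$ factors $V^*$ with $T$. Let $M_j$ be its support. By (E1), $M_j$
is the image of the flattening \eqref{flat_e} for $S=\{1,\ldots,j\}$. Thus,
\begin{equation}\label{chainM_e}
\dim M_0=D,\qquad\dim M_j\le KD,\qquad\Ent(\si_j)\ge\log\frac{D}{\la K}\,.
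\end{equation}
Contraction of the first remaining factor with a vector $\xi\in V$ defines
maps
$$t(\xi)\colon M_j\longrightarrow M_{j+1},\qquad0\le j\le4 .$$
The maps $t_a$ attached to the basis vectors satisfy
\begin{equation}\label{channel_e}
\sum_at_a^*t_a=1_{M_j},\qquad\sum_at_a\si_jt_a^*=\si_{j+1}.
\end{equation}
Since $y$ vanishes on $F_\theta^{\otimes5}$, we have $t(F_\theta)^5M_0=0$ for
every $\theta$.

\medskip
\noindent{\it Step 2 (a small cut):}
Consider the Kronecker module
$$z=\big(M_0\oplus\cdots\oplus M_4,\ M_1\oplus\cdots\oplus M_5\big)$$
over $V\oplus\C\iota$. Here $V$ acts by $t$, while $\iota$ kills $M_0$ and is
the identity on $M_1,\ldots,M_4$. For every $\theta$, the pair
$$\Big(\bigoplus_{j=0}^4t(F_\theta)^jM_0,\ \bigoplus_{j=1}^4t(F_\theta)^jM_0\Big)$$
is a submodule of $z_\theta$, so $\df(z_\theta)\ge D$. By Lemma \ref{restr_lmm}
and \eqref{chainM_e}, $z$ has a submodule $(U,W)$ with
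$$\dim U-\dim W\ge D-\frac{10KD}{\sqrt k}\,.$$
Let $\tau\in\C^*$ act by $\tau^j$ on $M_j$, in both the source and the target.
This action fixes $z(\iota)$ and rescales each $t(\xi)$, so it preserves the
closed set of submodules of given dimensions. Passing to the limit
$\tau\to0$, we may assume that $U=\bigoplus U_j$ and $W=\bigoplus W_j$ are
graded. Put $W_0=M_0$ and $U_5=0$. Then
\begin{equation}\label{cut_e}
U_j\subset W_j,\qquad t(V)U_j\subset W_{j+1},\qquad
\sum_{j=0}^5\dim(W_j/U_j)\le\frac{10KD}{\sqrt k}\,.
\end{equation}

\noindent{\it Step 3 (the cut carries mass):}
By \eqref{channel_e} and \eqref{cut_e}, the operator
$\sum_at_a^*(1-\pi_{W_{j+1}})t_a$ on $M_j$ lies between $0$ and $1$ and kills
$U_j$. It is therefore at most $1-\pi_{U_j}$. Pairing with $\si_j$ gives
$$\si_j(U_j)\le\si_{j+1}(W_{j+1}),\qquad0\le j\le4 .$$
Since $\si_0(W_0)=1$ and $\si_5(U_5)=0$, it follows that
$$\sum_{j=0}^5\big(\si_j(W_j)-\si_j(U_j)\big)\ge1 .$$
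For some $j$, the orthogonal complement of $U_j$ in $W_j$ thus has
$\si_j$-mass at least $1/6$. By \eqref{cut_e}, its dimension is at most
$10KD/\sqrt k$, and $10/\sqrt k<1$. Applying (E3) on $M_j$ with $n=KD$, we find
$$\Ent(\si_j)\le\log(2KD)+\frac16\log\frac{10}{\sqrt k}\,.$$
Comparison with \eqref{chainM_e} gives $\sqrt k\le10\,(2\la K^2)^6$. This
contradicts the choice of $k$ in \eqref{const_e}. Hence \eqref{small_e} fails,
which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{valley_thm}}
\label{end_subs}

Let $S',S\subset[5]$ be nonempty subsets of the same size $j$. Write
$$B\otimes B=\big(V^{S'}\otimes V^{S'^c}\big)\otimes
\big(V^S\otimes V^{S^c}\big)
\cong(E_j\otimes E_j)\otimes V^{S'^c}\otimes V^{S^c},$$
and let $R_{S',S}$ be the subspace corresponding to
$R_j\otimes V^{S'^c}\otimes V^{S^c}$. Its dimension is at most $G^2/h$. There
are $\binom{10}5-1=251$ such pairs $(S',S)$. Define
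$$R=B\otimes F+\sum_{S',S}R_{S',S}\,.$$
This subspace is defined over $\Q(\omega)$, and $\dim R\le252\,G^2/h$.

Suppose that $x=(P,Q)$ and $y=(Q,T)$ form a valley for $R$. Since
$B\otimes F\subset R$, we have $y(B)x(F)=0$. As $y$ is $\la$-injective,
$x(F)=0$. The transpose $x^t=(Q^*,P^*)$ is therefore a $\la$-injective module
vanishing on $F$. By Proposition \ref{lower_prp},
\begin{equation}\label{final_e}
\sum_{S\subset[5]}\rk_S(x^t)>K\dim Q .
\end{equation}

On the other hand, transposing \eqref{flat_e} shows that $\rk_S(x^t)$ is the
dimension of the span of the maps
$$v_{u,p}\in\Hom(V^S,Q),\qquad v_{u,p}(f)=x(f\otimes u)p,\qquad
u\in V^{S^c},\ p\in P .$$
Let $|S|=j\ge1$. The relations $R_{S',S}$, taken over all $S'$ of size $j$,
state exactly that each $v_{u,p}$ lies in $\Sol(y^{(j)})$. By Lemma
\ref{Han_lmm} and Proposition \ref{upper_prp},
$$\rk_S(x^t)\le4\la h^2\dim Q .$$
The same bound holds trivially for $S=\emptyset$. Summing over the $32$ subsets
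gives
$$\sum_{S\subset[5]}\rk_S(x^t)\le128\la h^2\dim Q=K\dim Q ,$$
contrary to \eqref{final_e}. \qed

\section{Algebras and spin chains}

\subsection{Proof of Corollary \ref{GS_cor}}

We take $\la=2$. Let $A$ be an algebra as in Theorem \ref{main_thm} with
$r<g^2/4$. It satisfies \eqref{GS_e} at $t=2/g$, and
\begin{itemize}
\item[$(*)$] every infinite-dimensional cyclic graded $A$-module has
exponential growth.
\end{itemize}

We next obtain $(*)$ with $d\ge2$ generators. Let $W=\bk^d$, and apply Theorem
\ref{main_thm} to $B=W^{\otimes n}$, with $n$ large and
$r=\lceil d^{\,n(2-c)}\rceil$. View $R$ as a subspace of $W^{\otimes2n}$, and put
$A=T(W)/(R)$. Fix $t$ with
$$d^{-1}<t<d^{-1+c/2}.$$
Then $1-dt<0$, while $rt^{2n}\to0$ as $n\to\infty$. Hence \eqref{GS_e} holds for
large $n$. If $M$ is an infinite-dimensional cyclic graded $A$-module, then
$\bigoplus_iM_{in}$ is such a module over $T(B)/(R)$. Thus $\dim M_{in}\ge2^i$,
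and $(*)$ follows.

It remains to derive the three assertions of the corollary from $(*)$. Let
$\bar A$ be an infinite-dimensional quotient of $A$, filtered by the length of
words in the generators. The associated graded space is a cyclic graded
$A$-module with the same growth function as $\bar A$. This proves (i).
Assertion (ii) follows, because a finitely generated algebra satisfying a
polynomial identity has finite Gelfand-Kirillov dimension \cite{Be}.

Finally, let $N$ be a finite-dimensional $A$-module on which $A_{>0}$ does not
act nilpotently. Some vector $v$ in a basis of $N$ then satisfies $A_iv\ne0$ for
all $i$. The external direct sum $\bigoplus_iA_iv$ is an infinite-dimensional
cyclic graded module with bounded Hilbert function, contrary to $(*)$. \qed

\subsection{Proof of Corollary \ref{chain_cor}}
\label{chain_subs}

Let $B=(\C^g)^*$, and let $R\subset B\otimes B$ be the annihilator of
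$\ker\Pi$. It is a very general subspace of dimension $r$. Put $A=T(B)/(R)$.

A vector $\psi\in(\C^g)^{\otimes\ell}$ is a linear form on $B^{\otimes\ell}$.
The summands of \eqref{chain_e} are positive semidefinite. Hence
$\mathcal H_\ell\psi=0$ if and only if $\psi$ vanishes on the degree $\ell$ part
of the ideal $(R)$. Thus,
$$\ker\mathcal H_\ell=A_\ell^{\,*}.$$
This space is nonzero by the Golod-Shafarevich theorem, so the chain is
frustration-free.

Given a nonzero $\psi\in A_\ell^{\,*}$, define a graded $A$-module $M$ by
$$M_n=A_n\big/\big\{a\in A_n\ :\ \psi(A_{\ell-n}\,a)=0\big\},\qquad
0\le n\le\ell .$$
The spaces $M_0$ and $M_\ell$ are $1$-dimensional. For $0<n<\ell$, the dimension
of $M_n$ is the Schmidt rank of $\psi$ between the first $\ell-n$ sites and the
last $n$ sites. Since $A_\ell M\ne0$, Theorem \ref{main_thm}(ii) gives
$$\sum_{n=0}^\ell\dim M_n\ge2^{\sqrt\ell-1},$$
and the bound follows. \qed

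\end{document}
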